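\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\title[Aspherical K\"ahler manifolds with non-zero Euler characteristic]{Geometric effects of a non-zero Euler characteristic on aspherical K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an aspherical compact K\"ahler manifold with non-zero Euler characteristic is hyperbolic almost everywhere. Its universal cover carries a bounded plurisubharmonic function whose complex Hessian is almost everywhere positive definite, and its entire curves fill a set of real codimension at least two. Moreover, its canonical bundle is ample and has positive holomorphic Euler characteristic. No curvature assumption and no linear representation is involved.

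The main step holds for every infinite Galois covering of a compact K\"ahler manifold: if the deck group has a non-zero $\ell^2$-Betti number, or is acylindrically hyperbolic, then the covering carries a negative plurisubharmonic function in some $L^p$. We also obtain the strict Hopf inequality for K\"ahler manifolds with the homotopy type of a non-positively curved manifold of rank one.
\end{abstract}
\maketitle

\section{Introduction}

A compact K\"ahler manifold $X$ of dimension $n$ is K\"ahler hyperbolic, in the sense of Gromov \cite{Gro91}, if some K\"ahler form acquires a bounded primitive on the universal cover $\tilde X$. Such a manifold contains no entire curve, is of general type, and satisfies $(-1)^n\chi(X)>0$ and $\chi(X,K_X)>0$. The definition was extended to nef and big classes in \cite{BDET}, where the degeneracy of entire curves was established. Looking for a condition that depends only on the homotopy type, Bei, Diverio and Trapani \cite{BDT} then introduced \emph{K\"ahler topological hyperbolicity}, which only asks that the class have non-zero top power. They showed that it excludes uniruledness, and Claudon showed in their appendix that it forces surfaces to be of general type.

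All these notions rest on a bounded primitive. Here we ask whether hyperbolicity can be read off classical topological invariants instead. In dimension one the answer is the uniformization theorem: an aspherical compact Riemann surface has a hyperbolic universal cover exactly when its Euler characteristic is non-zero. Our main result is a version of this in every dimension, and a partial converse to Gromov's theorem.

\begin{thm}[Cf. Theorem \ref{main}]\label{introA}
Let $X$ be an aspherical compact K\"ahler manifold of dimension $n$ with $\chi(X)\ne0$. Then:
\begin{enumerate}
\item $\tilde X$ carries a bounded plurisubharmonic function whose complex Hessian is positive definite almost everywhere;
\item the union of all entire curves in $X$ has Hausdorff dimension at most $2n-2$;
\item $X$ is projective, $K_X$ is ample, and $\chi(X,K_X)>0$.
\end{enumerate}
\end{thm}

This applies, for instance, to every aspherical surface of general type. The same conclusions hold if $X$ is only \emph{symplectically aspherical}, meaning that a K\"ahler form becomes exact on $\tilde X$ (see \cite{DDJ}), provided that $\pi_1(X)$ has a non-zero $\ell^2$-Betti number or is acylindrically hyperbolic.

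The bound in (2) is the one predicted by the Green--Griffiths--Lang conjecture. That conjecture is known when $\pi_1(X)$ has a generically large, Zariski dense representation into a semisimple group \cite{CDY}. In our setting no representation is available. As for (3), it is known that a generically large fundamental group together with $\chi(X,K_X)\neq0$ leads to general type, see \cite{Cam95,Kol95}. Here the non-vanishing of $\chi(X,K_X)$ is part of the conclusion. Boucksom and Diverio \cite{BD21} derived general type from a bounded strictly plurisubharmonic function on a covering. The point of Theorem \ref{introA} is that such a function, in an almost everywhere sense, is produced by topology alone.

\medskip

Its source is the next statement, which needs no asphericity. We abbreviate plurisubharmonic to psh.

\begin{thm}[Cf. Theorem \ref{Lp}]\label{introB}
Let $M$ be an infinite Galois covering of a compact K\"ahler manifold of dimension $n$, with deck group $\Gamma$. Suppose that $b^{(2)}_k(\Gamma)\ne0$ or $H^k_b(\Gamma,\ell^2\Gamma)\neq0$ for some $k\ge1$. Then $M$ carries a bounded negative psh function in $L^p$, with $p=(n+3)(k+1)$.
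\end{thm}

For aspherical manifolds the existence of such a function is in fact equivalent to the non-vanishing of an $\ell^2$-Betti number, and also to $\chi(X,K_X)>0$ (cf. Corollary \ref{equiv}). Another consequence concerns the Hopf problem. Jost--Zuo \cite{JZ} and Cao--Xavier \cite{CX} proved that $(-1)^n\chi(X)\ge0$ if $X$ has the homotopy type of a non-positively curved manifold. We show that the inequality is strict in rank one (cf. Corollary \ref{hopf}).

\medskip

The idea behind Theorem \ref{introB} is the following. A Monge--Amp\`ere equation provides negative functions on $M$ which are almost psh and whose sublevel sets have controlled size. The maximum of finitely many translates of such a function is again almost psh. If no psh function in $L^p$ arises in the limit, then translates of a sublevel set must have a very large intersection whenever they meet. This is a combinatorial property of $\Gamma$, which we call \emph{sparsity}, and it kills the $\ell^2$-cohomology. Next, a psh function in $L^p$ gives compactly supported cut-off functions whose gradient is controlled by a complex Hessian. On their support any primitive of the K\"ahler form is bounded, so Gromov's integration by parts becomes available again.

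Several ideas are borrowed. The concentration of Monge--Amp\`ere mass comes from Demailly and P\u aun \cite{DP04}. Its combination with the Hahn--Banach theorem in Section \ref{sec:first} follows Chiose \cite{Chi16} and Popovici \cite{Pop16}. Proposition \ref{vanish} is in the spirit of the vanishing theorems of Cheeger--Gromov \cite{CG86} and Monod--Shalom \cite{MS06}, and uses randomization as in Gaboriau's work \cite{Gab02}.

Two limitations should be stated. We do not prove that the exceptional set in (2) is contained in an algebraic subset, so the Green--Griffiths--Lang conjecture itself is not obtained. Nor do we know whether Theorem \ref{introB} holds for every K\"ahler topologically hyperbolic manifold.

\section{Sparse groups and $\ell^2$-cohomology}

We begin with the group-theoretic notion on which the paper is built. Let $\Gamma$ be a countable group, acting diagonally on $\Gamma^r$ by left multiplication. For $A\subset\Gamma$, the symbol $A^r$ denotes the Cartesian power.

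\begin{defn}\label{sparse}
Let $k\ge1$. We say that $\Gamma$ is \emph{$k$-sparse} if for every finite $S\subset\Gamma$ and every $\delta>0$ there is a non-empty finite $B\subset\Gamma$ such that, for $r=1,\dots,k+1$, the set $(SB)^r$ meets at most $\delta|B|^r$ orbits of $\Gamma$ in $\Gamma^r$.
\end{defn}

For example $\Z^d$ is $k$-sparse for all $k$, as one sees by taking large cubes.

\begin{prop}\label{vanish}
If $\Gamma$ is $k$-sparse, then $b_k^{(2)}(\Gamma)=0$ and $H^k_b(\Gamma,\ell^2\Gamma)=0$.
\end{prop}

\begin{proof}
For a finite symmetric set $S\ni1$, put
$$
\Sigma_j(S)=\{(g_0,\dots,g_j)\in\Gamma^{j+1}\mid g_a^{-1}g_b\in S\text{ for all }a,b\}.
$$
The spaces $\ell^2\Sigma_j(S)$, with the simplicial boundary $\partial$, form a Hilbert $\Gamma$-complex. Let $Z_S$ be the projection of $\ell^2\Sigma_k(S)$ onto the cycles, and $P_S$ the projection onto the orthogonal complement of the boundaries. For $S\subset S'$, let $\iota$ be the inclusion of complexes. By \cite[\S2]{CG86}, see also \cite[Theorem 6.13]{Luck},
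\begin{equation}\label{CG}
b^{(2)}_k(\Gamma)=\sup_S\inf_{S'\supset S}\rk(P_{S'}\,\iota\,Z_S),
\end{equation}
where $\rk$ is the von Neumann dimension of the closure of the image.

Fix $S$, $L\ge1$ and $0<\delta<1/L$, and take $B$ as in Definition \ref{sparse}. The case $r=1$ gives $|B|>L$. Let $\Pi\subset\Gamma$ be a random subset containing each element independently with probability $\lambda=L/|B|$. Order $B$, and set $\ell(g)=gb$, where $b$ is the first element of $B$ with $gb\in\Pi$. If there is none, set $\ell(g)=g$ and call $g$ \emph{exceptional}. This happens with probability at most $e^{-L}$.

For $S'$ large enough, independently of $\Pi$, the map $\ell$ induces a bounded chain map $\ell_*\colon\ell^2\Sigma_\bullet(S)\to\ell^2\Sigma_\bullet(S')$. It is homotopic to $\iota$ through the bounded prism operator
$$
(g_0,\dots,g_j)\mapsto\sum_i(-1)^i(g_0,\dots,g_i,\ell(g_i),\dots,\ell(g_j)).
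$$
Hence $P_{S'}\iota Z_S=P_{S'}\ell_*Z_S$. Equivariant random operators are matrices over a crossed product von Neumann algebra, whose trace $\mathbb E\tr_\Gamma$ extends $\tr_\Gamma$. The associated rank does not increase under composition. The image of $\ell_*$ lies in the closed span of $\ell(\Sigma_k(S))$, so
$$
\rk(P_{S'}\iota Z_S)\le\sum_{\mathbf h\in\Gamma\backslash\Gamma^{k+1}}\mathbb P\bigl[\mathbf h\in\ell(\Sigma_k(S))\bigr].
$$
By invariance, images of tuples with an exceptional entry contribute at most $(k+1)\,|\Gamma\backslash\Sigma_k(S)|\,e^{-L}$ to this sum. Any other image $\mathbf h$ has all its entries in $\Pi$, an event of probability $\lambda^r$ if $\mathbf h$ has $r$ distinct entries. These entries form an $r$-tuple whose orbit meets $(SB)^r$. So there are at most $C_k\delta|B|^r$ such orbits $\mathbf h$, where $C_k$ counts the patterns of repetitions. Altogether
$$
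\rk(P_{S'}\iota Z_S)\le C_Se^{-L}+(k+1)C_k\,\delta L^{k+1}.
$$
Letting $\delta\to0$ and then $L\to\infty$, we get $b_k^{(2)}(\Gamma)=0$ from \eqref{CG}.

Now let $c\colon\Gamma^{k+1}\to\ell^2\Gamma$ be an equivariant cocycle with $\sup\|c\|\le1$. Given $S$ and $\delta$, take $B$ as before and put
$$
c_B(g_0,\dots,g_k)=|B|^{-k-1}\sum_{b_0,\dots,b_k\in B}c(g_0b_0,\dots,g_kb_k).
$$
Averaging the prism formula gives $c-c_B=de_B$, with $e_B$ equivariant and $\sup\|e_B\|\le k$. By equivariance, the sum of $|c(\mathbf h)(1)|^2$ over a single orbit of tuples $\mathbf h$ is at most $1$. Thus, if all $g_i$ lie in $S$, the Cauchy--Schwarz inequality gives
$$
|c_B(g_0,\dots,g_k)(1)|\le|B|^{-k-1}\bigl(|B|^{k+1}\bigr)^{1/2}\bigl(\delta|B|^{k+1}\bigr)^{1/2}=\sqrt\delta .
$$
As $S$ exhausts $\Gamma$ and $\delta\to0$, every value of $c_B$ therefore tends weakly to zero. A pointwise weak limit $e$ of the $e_B$ is a bounded equivariant cochain with $de=c$.
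\end{proof}

\begin{rem}\label{acyl}
An acylindrically hyperbolic group satisfies $H^2_b(\Gamma,\ell^2\Gamma)\ne0$ by \cite{HO13,Osi16}, so it is not $2$-sparse.
\end{rem}

\section{Background on pluripotential theory on Galois coverings}

From now on $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\geq1$, and $\pi\colon M\to X$ is a connected Galois covering with infinite group $\Gamma$. We also write $\omega$ for $\pi^*\omega$, and $dd^c=i\partial\bar\partial$. A function $u\not\equiv-\infty$ is $\varepsilon\omega$-psh if it is locally the sum of a psh and a smooth function and $\varepsilon\omega+dd^cu\ge0$. Fix a closed ball $F\subset M$ whose interior has translates covering $M$, and put
$$
a_u(g)=\int_{gF}|u|\,\omega^n,\qquad g\in\Gamma.
$$

Non-positive $\omega$-psh functions whose supremum on a fixed compact set is bounded below form a compact family in $L^1_{\rm loc}$. By scaling, for non-empty compact sets $K,K'\subset M$ there is $C$ such that
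\begin{equation}\label{harnack}
\int_{K'}|u|\,\omega^n\le C\bigl(\varepsilon-\sup_Ku\bigr)
\end{equation}
for all $\varepsilon\ge0$ and all $\varepsilon\omega$-psh functions $u\le0$.

We shall use the calculus of Bedford and Taylor \cite{BT82} for bounded psh functions, in particular the \emph{comparison principle}. Let $u,v$ be bounded and $\varepsilon\omega$-psh, with $\{u<v\}$ relatively compact, and let $\Theta$ be a product of $n-j$ smooth closed positive $(1,1)$-forms. Then
\begin{equation}\label{comp}
\int_{\{u<v\}}(\varepsilon\omega+dd^cv)^j\wedge\Theta\le\int_{\{u<v\}}(\varepsilon\omega+dd^cu)^j\wedge\Theta .
\end{equation}

The next lemma is a known form of Skoda's estimate. We include the short proof.

\begin{lem}\label{skoda}
Let $\mathfrak m$ be a finite measure on $F$ giving mass $O(r^{2n-2+\delta})$ to balls of radius $r$, for some $\delta>0$. There are $c,C>0$ such that
$$
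\mathfrak m\{v<-t\}\le Ce^{-ct/a_v(1)}
$$
for all negative psh functions $v$ on $M$ and all $t>0$. In particular, for $1\le p<\infty$, we have $v\in L^p(M)$ if and only if $a_v\in\ell^p(\Gamma)$.
\end{lem}

\begin{proof}
Normalize $a_v(1)=1$. By \eqref{harnack}, $v$ is uniformly bounded in $L^1$ near $F$. In a chart, the mean $v_r(x)$ of $v$ over the sphere of centre $x$ and radius $r$ satisfies
$$
v_r(x)-v(x)=c_n\int_0^r\Delta v(\mathbb B(x,\rho))\,\rho^{1-2n}\,d\rho .
$$
Lelong's monotonicity formula gives $\Delta v(\mathbb B(x,\rho))\le C\rho^{2n-2}$, whence $v_r\ge-C|\log r|$ for small $r$. Fubini's theorem gives $\int(v_r-v)\,d\mathfrak m\le Cr^\delta$. If $r=e^{-ct}$ with $c$ small and $t$ large, then $\{v<-t\}\subset\{v_r-v>1\}$, and the estimate follows. Taking $\mathfrak m=\omega^n$, we see that $\int_{gF}|v|^p\omega^n$ is comparable to $a_v(g)^p$.
\end{proof}

\begin{lem}\label{MA}
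Let $\nu\ge0$ be a smooth compactly supported $(n,n)$-form on $M$. There is a smooth function $\psi\le0$, tending to $0$ at infinity, such that $\omega+dd^c\psi>0$ and
$$
(\omega+dd^c\psi)^n=e^\psi(\omega^n+\nu),\qquad\int_M(1-e^\psi)\,\omega^n\le\int_Me^\psi\nu .
$$
\end{lem}

\begin{proof}
Since $M$ is complete and has bounded geometry, the theorem of Cheng and Yau \cite[Theorem 4.4]{CY80} gives a solution $\psi$ of the equation, with $\omega+dd^c\psi>0$, which is bounded together with all its derivatives. The Omori--Yau maximum principle shows that $\psi\le0$, and that a bounded solution for $\nu=0$ vanishes. Any limit of translates of $\psi$ by elements tending to infinity is such a solution, so $\psi$ tends to $0$ at infinity. For $t>0$, \eqref{comp} gives
$$
\int_{\{\psi<-t\}}\omega^n\le\int_{\{\psi<-t\}}e^\psi(\omega^n+\nu),
$$
and we let $t\to0$.
\end{proof}

\section{Integrable plurisubharmonic functions on Galois coverings}

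This section contains the main tool of the paper. Together with Proposition \ref{vanish}, it gives Theorem \ref{introB}.

\begin{thm}\label{Lp}
If $\Gamma$ is not $k$-sparse, then $M$ carries a bounded negative psh function in $L^p$, with $p=(n+3)(k+1)$.
\end{thm}

We first construct the almost psh functions mentioned in the introduction. They exist on any infinite covering.

\begin{prop}\label{wells}
There are arbitrarily small $\varepsilon>0$ for which there exists a smooth $\varepsilon\omega$-psh function $u\le0$ such that the set $A=\{g\mid a_u(g)\ge1\}$ is finite and non-empty, and
\begin{equation}\label{doubling}
\sum_{g\in\Gamma}\min\{1,a_u(g)\}^{n+3}\le(n+3)|A|.
\end{equation}
\end{prop}

\begin{proof}
Fix a smooth compactly supported function $0\le f\le1$, equal to $1$ on $F$. For large $s$, Lemma \ref{MA} with $\nu=(e^{sf}-1)\omega^n$ gives a solution of
$$
(\omega+dd^c\psi)^n=e^{\psi+sf}\omega^n .
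$$
At a minimum point of $\psi$ we have $\psi+sf\ge0$, so $\psi\ge-s$ everywhere. At a positive maximum point of $\psi+sf$ we have $dd^c\psi\le Cs\,\omega$, so $e^{\psi+sf}\le(1+Cs)^n$ everywhere. Here the constants do not depend on $s$. It follows that $\psi\le-s/2$ on $F$, and that $\int(1-e^\psi)\omega^n\le Cs^n$. As $|\psi|\le(1+s)(1-e^\psi)$, we obtain
$$
a_\psi(1)\ge cs,\qquad\sum_ga_\psi(g)\le Cs^{n+1}.
$$

Let $N(t)$ be the number of $g$ with $a_\psi(g)\ge t$, so that $N(t)\le Cs^{n+1}/t$. Choose $t>0$ maximizing $t^{n+2}N(t)$. Then
$$
(cs)^{n+2}\le t^{n+2}N(t)\le Cs^{n+1}t^{n+1},
$$
so $t\to\infty$ with $s$. Put $u=\psi/t$ and $\varepsilon=1/t$. By maximality, $N(\lambda t)\le\lambda^{-n-2}|A|$ for all $\lambda>0$. The left-hand side of \eqref{doubling} equals $(n+3)\int_0^1\lambda^{n+2}N(\lambda t)\,d\lambda$, which gives the claim.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{Lp}]
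Suppose that $M$ has no bounded negative psh function in $L^p$. We show that $\Gamma$ is $k$-sparse. Fix a finite set $S\subset\Gamma$. For $\varepsilon,u,A$ as in Proposition \ref{wells}, put
$$
B=A^{-1},\qquad W(g)=\min\{1,a_u(g)\}^{n+3},
$$
and for $\mathbf h=(h_1,\dots,h_r)\in\Gamma^r$ put
$$
V(\mathbf h)=\sum_{x\in\Gamma}\prod_{i=1}^rW(h_i^{-1}x).
$$
We claim that, for each $r\le k+1$, the minimum of $V$ on $(SB)^r$ tends to infinity as $\varepsilon\to0$.

If not, there is a sequence $\varepsilon\to0$, with tuples $\mathbf h\in(SB)^r$, along which $V(\mathbf h)\le V_0$. Put $u_i=u\circ h_i^{-1}$, so that $a_{u_i}(x)=a_u(h_i^{-1}x)$. Since $h_i\in SA^{-1}$, we have $a_{u_i}(x)\ge1$ for some $x\in S$. By \eqref{harnack} with $K=F$ and $K'=SF$, we get $u_i\le-c$ on $F$ for small $\varepsilon$, where $0<c<1$ depends only on $S$. The function
$$
v=\max\{-1,u_1,\dots,u_r\}
$$
is $\varepsilon\omega$-psh, takes values in $[-1,0]$, and is at most $-c$ on $F$. Moreover $a_v\le a_{u_i}$ for every $i$, and $p\ge(n+3)r$. Hence
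$$
\sum_x\min\{1,a_v(x)\}^p\le V(\mathbf h)\le V_0 .
$$
A subsequence of these functions converges in $L^1_{\rm loc}$ to a psh function $v_\infty$ with values in $[-1,0]$. It is not identically zero, hence it is negative by the maximum principle. By Fatou's lemma $a_{v_\infty}\in\ell^p$, so $v_\infty\in L^p$ by Lemma \ref{skoda}. This contradiction proves the claim.

The function $V$ is constant on $\Gamma$-orbits, and by \eqref{doubling}
$$
\sum_{\mathbf h\in\Gamma\backslash\Gamma^r}V(\mathbf h)=\Bigl(\sum_gW(g)\Bigr)^r\le(n+3)^r|B|^r .
$$
By the claim, the number of orbits meeting $(SB)^r$ is therefore $o(|B|^r)$ as $\varepsilon\to0$. Thus $\Gamma$ is $k$-sparse.
\end{proof}

\begin{rem}
Non-amenability of $\Gamma$ would not suffice. The product of a curve of genus two and an elliptic curve is covered by the product of the disc and $\C$, where negative psh functions are constant along the second factor.
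\end{rem}

\section{Exact K\"ahler forms and first geometric consequences}\label{sec:first}

In this section and the next we make the following assumption.
\begin{itemize}
\item[$(*)$] We have $\omega=d\alpha$ on $M$ for some smooth real $1$-form $\alpha$, and $M$ carries a negative psh function $v\in L^p$, for some $1\le p<\infty$.
\end{itemize}
No growth condition is imposed on $\alpha$. After multiplying $v$ by a constant and taking the maximum with $-3$, we may assume that $-3\le v<0$ and $v=-3$ on $F$. Put $v_g=v\circ g^{-1}$, so that $v_g=-3$ on $gF$, and consider the $\Gamma$-invariant Borel set
$$
\mathcal N=\{x\in M\mid v_g(x)<-1\text{ for infinitely many }g\in\Gamma\}.
$$

\begin{prop}\label{curves}
Under $(*)$, the set $\mathcal N$ has Hausdorff dimension at most $2n-2$, and every entire curve in $X$ is contained in $\pi(\mathcal N)$.
\end{prop}

\begin{proof}
Let $\mathfrak m$ be a measure as in Lemma \ref{skoda}. Then
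$$
\sum_g\mathfrak m\{v_g<-1\}\le C\sum_ge^{-c/a_v(g^{-1})}\le C'\sum_ga_v(g)^p<\infty,
$$
so $\mathfrak m(\mathcal N\cap F)=0$ by the Borel--Cantelli lemma. Frostman's lemma gives the bound on the dimension.

An entire curve lifts to a non-constant map $f\colon\C\to M$, and each $v_g\circ f$ is constant by Liouville's theorem. If $f(\C)$ meets infinitely many of the sets $gF$, it is thus contained in $\mathcal N$. Otherwise $f(\C)$ is relatively compact, and $\alpha$ is bounded on it. Let $A(r)$ be the area of $f$ on the disc of radius $r$, and $L(r)$ the length of its boundary. Stokes' formula and the Cauchy--Schwarz inequality give
$$
A(r)^2\le CL(r)^2\le C'rA'(r).
$$
This is impossible, as $\int^\infty dr/r$ diverges.
\end{proof}

The main result of this section is the following.

\begin{thm}\label{strict}
Under $(*)$, there are a bounded psh function $U$ on $M$ and a bounded measurable function $h\ge0$, positive almost everywhere, such that $dd^cU\ge h\,\omega$.
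\end{thm}

To prove it we need suitable cut-off functions. For a finite set $\Gamma_0\subset\Gamma$, put
$$
E=\{x\in F\mid v_g(x)\ge-1\text{ for all }g\notin\Gamma_0\}.
$$
As $\Gamma_0$ grows, these sets exhaust $F\setminus\mathcal N$. Fix $\Gamma_0$ such that $E$ has positive volume. Choose a relatively compact open set $D\supset F\cup\Gamma_0F$, and let $\Sigma$ be the finite set of those $g$ for which $gF$ meets $\partial D$. Note that $\Sigma\cap\Gamma_0=\emptyset$.

Choose smooth functions $\tau_0,\dots,\tau_n\colon[-3,0]\to[0,1]$ which vanish on $[-3,-2]$, with $\tau_0=1$ on $[-1,0]$ and $\tau_{i+1}=1$ near $\supp\tau_i$. Define
$$
\xi_i=\mathbf 1_D\prod_{g\in\Sigma}\tau_i(v_g),\qquad w=\frac1{|\Sigma|}\sum_{g\in\Sigma}e^{v_g}-1 .
$$
Near each point of $\partial D$, some $v_g$ with $g\in\Sigma$ equals $-3$. So $\xi_i$ has compact support in $D$, and it is locally a smooth function of finitely many bounded psh functions. Moreover $\xi_0=1$ on $E$. The function $w$ is psh, $-1\le w\le0$, and $dd^cw\ge c\sum_{g\in\Sigma}dv_g\wedge d^cv_g$. The chain rule thus gives
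\begin{equation}\label{grad}
d\xi_i\wedge d^c\xi_i\le C\,\xi_{i+1}^2\,dd^cw,\qquad 0\le i<n,
\end{equation}
also after multiplication by any of the currents $\Theta$ in the next lemma.

\begin{lem}\label{poincare}
There is $C$ such that, for $0\le i<n$,
$$
\int\xi_i^2\,\omega\wedge\Theta\le C\int\xi_{i+1}^2\,dd^cw\wedge\Theta
$$
whenever $\Theta$ is a smooth closed positive $(n-1,n-1)$-form or one of the currents $(dd^cw)^j\wedge\omega^{n-1-j}$. In particular $\int_D(dd^cw)^n>0$.
\end{lem}

\begin{proof}
The form $\alpha$ is bounded on $D$. By Stokes' formula and the Cauchy--Schwarz inequality,
\begin{align*}
\int\xi_i^2\,\omega\wedge\Theta&=-2\int\xi_i\,d\xi_i\wedge\alpha\wedge\Theta\\
&\le C\Bigl(\int\xi_i^2\,\omega\wedge\Theta\Bigr)^{1/2}\Bigl(\int d\xi_i\wedge d^c\xi_i\wedge\Theta\Bigr)^{1/2},
\end{align*}
and we apply \eqref{grad}. Using this inequality successively for $i=j=0,\dots,n-1$, we find
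$$
0<\int\xi_0^2\,\omega^n\le C^n\int\xi_n^2\,(dd^cw)^n.\qedhere
$$
\end{proof}

From now on we write $\xi=\xi_0$.

\begin{lem}\label{concentrate}
There is a constant $C_0$ with the following property. Let $0<\varepsilon\le1$, and let $\mu\ge0$ be a smooth compactly supported $(n,n)$-form of total mass $1$. Then there are smooth functions $u_j\le0$ such that the forms $\theta_j=\varepsilon\omega+dd^cu_j$ are positive and
$$
\theta_j^n\ge h_j\mu,\qquad\sup_{\overline D}u_j\ge-C_0,\qquad\int\xi^2\,\theta_j^{n-1}\wedge\omega\le C_0,
$$
where $0\le h_j\le1$ and $h_j\to1$ almost everywhere.
\end{lem}

\begin{proof}
Put $\psi_0=0$, and let $\psi_j$ be given by Lemma \ref{MA} for $\nu_j=\varepsilon^{-n}e^{-\psi_{j-1}}\mu$. The sequence $\psi_j$ is non-increasing. Indeed $\psi_1\le0$, and if $\psi_j\le\psi_{j-1}$ then $\nu_j\le\nu_{j+1}$. At a positive maximum of $\psi_{j+1}-\psi_j$ we would then have
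$$
e^{\psi_{j+1}}(\omega^n+\nu_{j+1})\le e^{\psi_j}(\omega^n+\nu_j)\le e^{\psi_j}(\omega^n+\nu_{j+1}),
$$
which is absurd. Put $u_j=\varepsilon\psi_j$ and $h_j=e^{\psi_j-\psi_{j-1}}\le1$. Then
$$
\theta_j^n=\varepsilon^ne^{\psi_j}\omega^n+h_j\mu,\qquad\varepsilon^n\int(1-e^{\psi_j})\,\omega^n\le1 .
$$
On the relatively compact set $\{u_j<-1\}$ we have $e^{\psi_j}\le1-e^{\psi_j}$. Hence
\begin{equation}\label{mass}
\int_{\{u_j<-1\}}\theta_j^n\le2 .
\end{equation}

By Lemma \ref{poincare} we can fix $t>0$ with $t^n\int_D(dd^cw)^n>2$. From \eqref{comp} and \eqref{mass} we get
$$
t^n\int_{\{u_j<tw-1\}}(dd^cw)^n\le2 .
$$
So $D$ is not contained in $\{u_j<tw-1\}$, and $\sup_{\overline D}u_j\ge-t-1$. In particular the decreasing limit of the $\psi_j$ is finite almost everywhere, and $h_j\to1$ almost everywhere.

By Lemma \ref{poincare}, it remains to bound $\int_Ddd^cw\wedge\theta_j^{n-1}$. We have
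$$
\{u_j<-2\}\subset\{u_j<w-1\}\subset\{u_j<-1\}.
$$
Applying \eqref{comp} with $\Theta=\theta_j^{n-1}$, and then \eqref{mass}, we see that the set $\{u_j<-2\}$ contributes at most $2$. On $\{u_j>-3\}$ we may replace $u_j$ by $\max\{u_j,-3\}$. The contribution of $D\cap\{u_j>-3\}$ is then uniformly bounded by the Chern--Levine--Nirenberg inequalities.
\end{proof}

\begin{prop}\label{weight}
There is a negative psh function $\varphi$ on $M$ such that
$$
dd^c\varphi\ge\xi^2\omega+d\xi\wedge d^c\xi .
$$
\end{prop}

\begin{proof}
Let $\mathcal K$ be the set of psh functions $u\le0$ with $a_u(1)\le C_1$. It is convex and compact in $L^1_{\rm loc}$. By \eqref{harnack} we can choose $C_1$ so that $\mathcal K$ contains every psh function $u\le0$ with $\sup_{\overline D}u\ge-C_0$. Put $c=1/(4nC_0)$. We first show that for every smooth compactly supported $(n-1,n-1)$-form $T\ge0$ there is $u\in\mathcal K$ with
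\begin{equation}\label{test}
\int T\wedge(dd^cu-c\,\xi^2\omega)\ge0 .
\end{equation}

Let $m=\int\xi^2T\wedge\omega$. If $m=0$ we take $u=0$. Otherwise put $\mu_0=m^{-1}\xi^2T\wedge\omega$, and apply Lemma \ref{concentrate} to a smooth $\mu$ close to $\mu_0$ in $L^1$. For large $j$ we have $\int\sqrt{h_j\,\mu\,\mu_0}\ge1/2$. The form $\theta=\theta_j$ satisfies $\omega\le(\tr_\theta\omega)\,\theta$, which gives the pointwise inequality of densities
$$
(T\wedge\theta)\,(\theta^{n-1}\wedge\omega)\ge\tfrac1n\,(T\wedge\omega)\,\theta^n .
$$
We multiply by $\xi^2$, take square roots and integrate. By the Cauchy--Schwarz inequality,
$$
C_0\int T\wedge\theta\ge\Bigl(\int T\wedge\theta\Bigr)\Bigl(\int\xi^2\theta^{n-1}\wedge\omega\Bigr)\ge\frac m{4n}.
$$
Letting $\varepsilon\to0$ and extracting an $L^1_{\rm loc}$ limit of the functions so obtained, we get \eqref{test}.

Given finitely many forms $T_1,\dots,T_l$, consider the image of $\mathcal K$ in $\mathbb R^l$ under the corresponding left-hand sides of \eqref{test}. It is compact and convex. It meets the non-negative orthant, for otherwise a separating functional would give a non-negative combination of the $T_i$ violating \eqref{test} for all $u\in\mathcal K$. By compactness, a single $u\in\mathcal K$ satisfies \eqref{test} for all $T$, that is, $dd^cu\ge c\,\xi^2\omega$. In view of \eqref{grad}, a large multiple of $u+w$ has the required property.
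\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
The function $e^\varphi$ is psh, takes values in $[0,1]$, and satisfies $dd^ce^\varphi\ge e^\varphi\xi^2\omega$. The coefficient is positive almost everywhere on $E$. By Proposition \ref{curves}, countably many translates of such sets $E$ cover almost all of $M$. We add the corresponding translates of the functions $e^\varphi$ with summable positive coefficients.
\end{proof}

\section{Holomorphic forms and positivity of the canonical bundle}

We now turn to the consequences for $K_X$.

\begin{thm}\label{canonical}
Under $(*)$, the manifold $X$ is projective, $K_X$ is ample, and
$$
\chi(X,K_X)=h^{n,0}_{(2)}(M)>0 .
$$
\end{thm}

Here $h^{q,0}_{(2)}(M)$ is the von Neumann dimension of the space of $L^2$ holomorphic $q$-forms. The proof relies on the next proposition.

\begin{prop}\label{forms}
Under $(*)$, the following properties hold.
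\begin{enumerate}
\item For $q<n$, every $L^2$ holomorphic $q$-form on $M$ vanishes.
\item The $L^2$ holomorphic $n$-forms generate the $1$-jets of $K_M$ at some point.
\end{enumerate}
\end{prop}

\begin{proof}
An $L^2$ holomorphic $q$-form $\beta$ on a complete K\"ahler manifold is closed. So $\Theta=i^{q^2}\beta\wedge\bar\beta\wedge\omega^{n-q-1}$ is closed, positive and integrable. Let $\zeta_j\geq0$ be compactly supported functions with uniformly bounded $C^2$ norm, equal to $1$ on an exhausting sequence of compact sets. With $U$ and $h$ as in Theorem \ref{strict},
$$
\int\zeta_jh\,\omega\wedge\Theta\le\int\zeta_j\,dd^cU\wedge\Theta=\int U\,dd^c\zeta_j\wedge\Theta\longrightarrow0 .
$$
Hence $\beta=0$, which proves (1).

For (2) we use Demailly's $L^2$ estimate on complete K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{Dem82}, in the following form. Let $\Phi$ be psh, let $f\in W^{1,2}$ be a real function with compact support such that $df\wedge d^cf\le\delta\,dd^c\Phi$, and let $\sigma_0$ be a holomorphic $n$-form near $\supp f$. Then there is a holomorphic $n$-form $\sigma$ on $M$ with
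\begin{equation}\label{L2}
\int_M|\sigma-f\sigma_0|^2e^{-\Phi}\le\delta\int_{\supp f}|\sigma_0|^2e^{-\Phi},
\end{equation}
provided that the right-hand side is finite.

Take $\varphi$ as in Proposition \ref{weight}. Let $x\in E$ be a density point of $E$ and a Lebesgue point of the measure $dd^c\varphi$. Choose coordinates $z$ centred at $x$, and put $y=\sqrt m\,z$. As $m\to\infty$, the current $dd^c(m\varphi)$, read in the coordinates $y$, converges weakly to $dd^cQ$ for a positive definite Hermitian form $Q(y)$. Fix $R\ge2$. Solving the $dd^c$-equation on a ball, we find holomorphic functions $P_m$ on $\{|y|<2R\}$ such that
$$
\varphi_m:=m\varphi-\operatorname{Re}P_m\longrightarrow Q\quad\text{in }L^1_{\rm loc}.
$$
By \cite[Theorem 0.2]{DK01} we also have $e^{-\varphi_m}\to e^{-Q}$ in $L^1_{\rm loc}$. By Hartogs' lemma, $\varphi_m\le1+\max_{|y|\le1}Q$ on $\{|y|\le1\}$ for large $m$.

Let $\vartheta$ be a smooth function with values in $[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Put $f=\vartheta(y/R)\,\xi$. Proposition \ref{weight} gives
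$$
df\wedge d^cf\le\frac{Cm}{R^2}\,\xi^2\omega+2\,d\xi\wedge d^c\xi\le\Bigl(\frac C{R^2}+\frac2m\Bigr)dd^c(m\varphi).
$$
For $b\in\{1,y_1,\dots,y_n\}$, apply \eqref{L2} to $\Phi=m\varphi$ and
$$
\sigma_0=b\,e^{P_m/2}\,dy_1\wedge\dots\wedge dy_n .
$$
The resulting form $\sigma$ is in $L^2$, because $\varphi<0$. Write $\sigma=b_m\,e^{P_m/2}\,dy_1\wedge\dots\wedge dy_n$ near $x$. Since $\int_{\C^n}|b|^2e^{-Q}<\infty$, and since $\xi\to1$ in measure on $\{|y|<1\}$, we obtain
$$
\limsup_{m\to\infty}\|b_m-b\|_{L^2(|y|<1)}\le C/R,
$$
with $C$ independent of $R$. Taking first $R$ and then $m$ large, we conclude from the Cauchy estimates that these $n+1$ forms have independent $1$-jets at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canonical}]
By Atiyah's $L^2$-index theorem \cite{Ati76}, together with Serre duality and Hodge symmetry for $L^2$ harmonic forms,
$$
\chi(X,K_X)=\sum_q(-1)^{n-q}h^{q,0}_{(2)}(M).
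$$
By Proposition \ref{forms} this equals $h^{n,0}_{(2)}(M)$, which is positive.

The Bergman kernel of $M$ is $\Gamma$-invariant, so it defines a singular metric on $K_X$ with semipositive curvature. By Proposition \ref{forms}(2), the curvature is smooth and strictly positive on a non-empty open set. Hence $K_X$ is big \cite[Theorem 1.2]{Bou02}, and $X$ is projective by Moishezon's theorem. Finally, $X$ contains no rational curve, since such a curve would lift to $M$, where $\omega$ is exact. A projective manifold of general type without rational curves has ample canonical bundle, see \cite[p.~219]{Deb01}.
\end{proof}

\section{Aspherical K\"ahler manifolds}

We finally put the previous results together.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold. Conclusions (1)--(3) of Theorem \ref{introA} hold in each of the following cases:
\begin{enumerate}
\item[(a)] $X$ is aspherical and $\chi(X)\ne0$;
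\item[(b)] $X$ is symplectically aspherical and $b_k^{(2)}(\pi_1(X))\ne0$ for some $k$;
\item[(c)] $X$ is symplectically aspherical and $\pi_1(X)$ is acylindrically hyperbolic.
\end{enumerate}
\end{thm}

\begin{proof}
Take $M=\tilde X$. In all cases a K\"ahler form is exact on $M$, so $\Gamma=\pi_1(X)$ is infinite and $b_0^{(2)}(\Gamma)=0$. If $X$ is aspherical, then $\chi(X)=\sum_k(-1)^kb_k^{(2)}(\Gamma)$, so (a) is a special case of (b). In cases (b) and (c), Proposition \ref{vanish} and Remark \ref{acyl} show that $\Gamma$ fails to be $k$-sparse for some $k$. Thus $(*)$ holds by Theorem \ref{Lp}. We conclude by Theorem \ref{strict}, Proposition \ref{curves} and Theorem \ref{canonical}.
\end{proof}

The next corollary extends to all dimensions the dichotomy between the disc and the plane.

\begin{cor}\label{equiv}
For an aspherical compact K\"ahler manifold $X$ of positive dimension, the following are equivalent:
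\begin{enumerate}
\item $\pi_1(X)$ has a non-zero $\ell^2$-Betti number;
\item $\pi_1(X)$ fails to be $k$-sparse for some $k$;
\item $\tilde X$ carries a negative psh function in $L^p$ for some $1\le p<\infty$;
\item $\chi(X,K_X)>0$.
\end{enumerate}
They hold for every aspherical surface of general type.
\end{cor}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4) are Proposition \ref{vanish}, Theorem \ref{Lp} and Theorem \ref{canonical}. If (4) holds, Atiyah's theorem gives a non-zero $L^2$ harmonic form on $\tilde X$. Since $\tilde X$ is contractible, (1) follows. Surfaces of general type satisfy $\chi(\mathcal O_X)>0$, which is (4).
\end{proof}

In particular, an acylindrically hyperbolic group which is the fundamental group of an aspherical compact K\"ahler $n$-fold has $b^{(2)}_n>0$. This gives a strict form of the Hopf inequality.

\begin{cor}\label{hopf}
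Let $X$ be a compact K\"ahler manifold of dimension $n$, homotopy equivalent to a closed Riemannian manifold of non-positive sectional curvature and rank one. Then $(-1)^n\chi(X)>0$, and the conclusions of Theorem \ref{introA} hold.
\end{cor}

\begin{proof}
The manifold $X$ is aspherical, and $\pi_1(X)$ is acylindrically hyperbolic by \cite{Sis18,Osi16}. So Theorem \ref{main}(c) applies. The K\"ahler form has a primitive of linear growth on $\tilde X$, and therefore $L^2$ harmonic forms vanish outside degree $n$ by \cite{JZ,CX}. Hence
$$
(-1)^n\chi(X)=b_n^{(2)}(\tilde X)\ge h^{n,0}_{(2)}(\tilde X)>0.\qedhere
$$
\end{proof}

We close with the two problems left open in the introduction.

\begin{quest}
In Theorem \ref{main}, are the entire curves contained in a proper algebraic subset? Does the universal cover of every K\"ahler topologically hyperbolic manifold carry a negative psh function in some $L^p$?
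\end{quest}

\begin{thebibliography}{BDET24}

\bibitem[Ati76]{Ati76} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), 43--72.

\bibitem[BT82]{BT82} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem[BDET24]{BDET} F. Bei, S. Diverio, P. Eyssidieux and S. Trapani, \emph{Weakly K\"ahler hyperbolic manifolds and the Green--Griffiths--Lang conjecture}, J. Reine Angew. Math. 807 (2024).

\bibitem[BDT25]{BDT} F. Bei, S. Diverio and S. Trapani, \emph{Geometric effects of hyperbolic cohomology classes on K\"ahler manifolds}, with an appendix by B. Claudon, arXiv preprint, 2025.

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002), 1043--1063.

\bibitem[BD21]{BD21} S. Boucksom and S. Diverio, \emph{A note on Lang's conjecture for quotients of bounded domains}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).

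\bibitem[CDY22]{CDY} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[Cam95]{Cam95} F. Campana, \emph{Fundamental group and positivity of cotangent bundles of compact K\"ahler manifolds}, J. Algebraic Geom. 4 (1995), 487--502.

\bibitem[CX01]{CX} J. Cao and F. Xavier, \emph{K\"ahler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature}, Math. Ann. 319 (2001), 483--491.

\bibitem[CG86]{CG86} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986), 189--215.

\bibitem[CY80]{CY80} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544.

\bibitem[Chi16]{Chi16} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016), 603--615.

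\bibitem[Deb01]{Deb01} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem[Dem82]{Dem82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem[DK01]{DK01} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 525--556.

\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004), 1247--1274.

\bibitem[DDJ26]{DDJ} L. F. Di Cerbo, A. Dranishnikov and E. Jauhari, \emph{Symplectically aspherical K\"ahler manifolds, scalar curvature, and the fundamental group}, arXiv:2607.05170.

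\bibitem[Gab02]{Gab02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem[Gro91]{Gro91} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.

\bibitem[HO13]{HO13} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013), 2635--2665.

\bibitem[JZ00]{JZ} J. Jost and K. Zuo, \emph{Vanishing theorems for $L^2$-cohomology on infinite coverings of compact K\"ahler manifolds and applications in algebraic geometry}, Comm. Anal. Geom. 8 (2000), 1--30.

\bibitem[Kol95]{Kol95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[L\"uc02]{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

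\bibitem[MS06]{MS06} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006), 825--878.

\bibitem[Osi16]{Osi16} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016), 649--655.

\bibitem[Sis18]{Sis18} A. Sisto, \emph{Contracting elements and random walks}, J. Reine Angew. Math. 742 (2018), 79--114.

\end{thebibliography}

\end{document}
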